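\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\cyl}{\mathbf{Z}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\intr}{int}

\begin{document}
\title[Negligible sets and the non-squeezing problem]{Negligible sets and the
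non-squeezing problem with barriers in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$ and $R>r>0$. We show that the least Hausdorff dimension of a
closed set whose removal allows the ball of radius $R$ in $\R^{2n}$ to embed
symplectically into the cylinder of radius $r$ is exactly $n$. We also show that
the least Hausdorff dimension of a compact subset of that ball which admits no
such embedding is exactly $n$.
\end{abstract}
\maketitle

\section{Introduction}
In 1985 Gromov \cite{Gromov} proved that the open ball
$\ball(R)\subseteq\R^{2n}$ has no symplectic embedding into the cylinder
$\cyl(r)=\{x_1^2+y_1^2<r^2\}$ when $R>r$. By an earlier result of Katok
\cite{Katok}, the obstruction disappears once a suitable set of arbitrarily
small volume is removed. In 2001 Biran \cite{Biran} found that the removal of a
Lagrangian complex, which has no volume at all, can already lower the Gromov
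width of a manifold. Let us call a relatively closed set $E\subseteq\ball(R)$ a
\emph{barrier} for $(R,r)$ if $\ball(R)\setminus E$ embeds symplectically into
$\cyl(r)$. Sackel, Song, Varolgunes and Zhu \cite{SSVZ} posed the problem of
finding the least dimension of a barrier. In $\R^4$ they proved that every
barrier has lower Minkowski dimension at least $2$, and that this is optimal for
$R\leq\sqrt2\,r$; Brendel's appendix extends the range to $R<\sqrt3\,r$. Barriers
for all ratios $R/r$ were then obtained by Haim-Kislev, Hind and Ostrover
\cite{HHO}, from symplectic submanifolds of dimension $2n-2$, and by Opshtein
and Schlenk \cite{OS}, from Lagrangian complexes in $\R^4$.

Swoboda and Ziltener \cite{SZ} asked the complementary question: how large must
$R/r$ be for $\ball(R)$ to contain a compact set of Hausdorff dimension at most
$d$ which does not embed into $\cyl(r)$? Here a set is said to embed if some open
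neighborhood of it embeds symplectically. They showed that every $R>r$ will do
for $d=2n-1$ \cite{SZ0}, and that every $R>\sqrt2\,r$ will do for $d=n$
\cite{SZ}. In the other direction, Guggisberg and Ziltener \cite{GZ} squeezed
bounded $\HM^n$-null sets into arbitrarily thin cylinders, under the assumption
that they are covered by countably many Lipschitz images of $\R^n$.

As far as we know, both problems have remained open, and the first one is open
even for Minkowski dimension when $n\geq3$. The lower bound in \cite{SSVZ} uses
foliations by holomorphic spheres, which belong to dimension four. It measures
the barrier against the area of a holomorphic curve, so it detects two
dimensions only. One may instead move a closed Lagrangian submanifold off the
barrier and use its minimal symplectic area. This detects $n$ dimensions, but with
the submanifolds of \cite{SZ} it says nothing for $R\leq\sqrt2\,r$.

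We solve both problems for all $n\geq 2$ and all $R>r$. The plan comes from
Fang's work on Plateau's problem \cite{Fang}. In his version of the
Federer--Fleming deformation theorem \cite{FF}, centers of radial projections are
chosen by averaging, and the purely unrectifiable part of a set costs nothing. If
the rectifiable part is small, a whole neighborhood of the set is pushed into a
lower skeleton \cite[Theorem 3.7]{Fang}, where it has no effect on homological
conditions \cite[Lemma 6.2]{Fang}. We carry this out with symplectic maps. The
radial projections become cotangent lifts for the upper bound and a Liouville
flow for the lower bound. Accordingly, we call a Borel set \emph{negligible} if
it has $\sigma$-finite $\HM^n$ measure and is purely $n$-unrectifiable. Every
Borel set with $\HM^n(E)=0$ is negligible.

\begin{theorem}\label{thm:barrier}
Suppose $n\geq2$ and $R>r>0$. Then
\begin{itemize}
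\item no barrier for $(R,r)$ is negligible; in particular every barrier $E$
satisfies $\HM^n(E)>0$;
\item there is a barrier for $(R,r)$ which is the intersection of $\ball(R)$ with
finitely many parallel affine Lagrangian planes.
\end{itemize}
\end{theorem}

Since Hausdorff dimension does not exceed lower Minkowski dimension, this
answers the first problem for either notion.

\begin{corollary}
Let $n$, $R$ and $r$ be as in Theorem \ref{thm:barrier}. The least Hausdorff
dimension and the least Minkowski dimension of a barrier for $(R,r)$ are both
equal to $n$.
\end{corollary}

The lower bound rests on the fact that an $n$-dimensional skeleton can retain
almost all the rigidity of the ball. We take the skeleton of the complement of
many hyperplanes in $\CP^n$. Every neighborhood of it contains a rescaled copy of
the whole complement, and there Gromov's spheres accumulate on an algebraic
curve. We bound their area from below by counting intersections with the
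hyperplanes. This gives the first half of the next theorem, and the second half
comes from the deformation theorem in Section \ref{sec:def}.

\begin{theorem}\label{thm:small}
Suppose $n\geq2$ and $R>r>0$. Then
\begin{itemize}
\item there is a compact set in $\ball(R)$, covered by countably many Lipschitz
images of $\R^n$, which does not embed into $\cyl(r)$;
\item every compact negligible set in $\R^{2n}$ embeds into $\cyl(r)$.
\end{itemize}
\end{theorem}

\begin{corollary}
Suppose $n\geq2$ and $0\leq d\leq 2n$. Let $R(n,d)$ be the infimum of the radii
$R$ such that $\ball(R)$ contains a compact set of Hausdorff dimension at most
$d$ which does not embed into $\cyl(1)$. Then $R(n,d)=\infty$ for $d<n$, and
$R(n,d)=1$ for $d\geq n$.
\end{corollary}

Several other ideas are borrowed. Skeleta of divisor complements were brought
into embedding problems by Biran \cite{Biran}. Estimating the area of a sphere by
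the discs which remain outside a neighborhood of a Lagrangian is the method of
Cieliebak and Mohnke \cite{CM}. Section \ref{sec:def} uses the lifting step of
symplectic folding \cite{LM,Schlenk}, and functions with small values and large
gradient, as in \cite{LS,Polterovich}. General position for null sets appears in
\cite{GZ}, and the addition of two-dimensional pieces to force exactness is taken
from \cite{SZ}.

\section{Preliminary}
Throughout, $n\geq2$. Points of $\R^{2n}=\C^n$ are written $(x,y)$ with
$x,y\in\R^n$, and
\[
\omega_0=\sum_i dx_i\wedge dy_i,\qquad
\lambda_0=\frac12\sum_i(x_i\,dy_i-y_i\,dx_i).
\]
All embeddings are smooth. A symplectic embedding $\varphi$ of an open set
$U\subseteq\R^{2n}$ into $\R^{2n}$ is called \emph{exact} if the closed form
$\varphi^*\lambda_0-\lambda_0$ is exact on $U$. The Hamiltonian vector field of
$H$ is defined by $\omega_0(X_H,\cdot)=dH$, so that $\dot x=\partial_yH$ and
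$\dot y=-\partial_xH$.

We normalize $\HM^n$ to agree with Lebesgue measure on $\R^n$. A set is
$n$-rectifiable if $\HM^n$-almost all of it is covered by countably many
Lipschitz images of $\R^n$. It is purely $n$-unrectifiable if it meets each such
image in an $\HM^n$-null set. A Borel set $E$ of $\sigma$-finite $\HM^n$ measure
splits as $E=E^{rec}\sqcup E^{irr}$, with $E^{rec}$ rectifiable and $E^{irr}$
negligible. Diffeomorphisms preserve negligible sets.

We will use three known theorems. The first part of the following one is the
Besicovitch--Federer projection theorem \cite[Theorem 18.1]{Mattila}, and the
second is due to Hovila \cite{Hovila}. Both are stated there for sets of finite
measure, and pass to countable unions.

\begin{theorem}\label{thm:proj}
Let $E\subseteq\R^{2n}$ be negligible. The orthogonal projection of $E$ onto $T$
is $\HM^n$-null
\begin{itemize}
\item for almost every $T$ in the Grassmannian of $n$-dimensional subspaces;
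\item for almost every $T$ in the Grassmannian of Lagrangian subspaces.
\end{itemize}
\end{theorem}

The second is the existence result behind the non-squeezing theorem; see
\cite{Gromov} and \cite[Section 9.3]{MS}.

\begin{theorem}\label{thm:gromov}
Let $N=S^2\times\mathbb{T}^{2n-2}$ carry the sum $\omega_N$ of an area form and a
constant symplectic form. For every $\omega_N$-compatible almost complex
structure $J$, every point of $N$ lies on a $J$-holomorphic sphere in the class
$[S^2\times\{pt\}]$.
\end{theorem}

The third combines the compactness theorem and the extension theorem of Bishop
\cite{Bishop}; see also \cite{Chirka}.

\begin{theorem}\label{thm:bishop}
Let $D\subseteq\CP^n$ be an algebraic hypersurface, and let
$G_1\subseteq G_2\subseteq\cdots$ be open sets with union $\CP^n\setminus D$. Let
$C_i$ be a closed analytic subset of $G_i$ of pure complex dimension one. Suppose
that the $C_i$ have a common point and uniformly bounded Fubini--Study area. Then
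a subsequence converges in $\CP^n\setminus D$, in local Hausdorff distance, to a
nonempty set $C$ whose closure in $\CP^n$ is an analytic set of pure dimension
one.
\end{theorem}

\section{Symplectic deformation theorem}\label{sec:def}
The goal of this section is to squeeze the complement of finitely many fibers
$\{p\}\times\R^n$. We begin by pushing radially away from the points $p$.

\begin{lemma}\label{le:holes}
Let $P\subseteq\R^n$ be finite, and let $\rho_p\in(0,1]$, $p\in P$, be such that
the closed balls with center $p$ and radius $3\rho_p$ are disjoint. Then
$\{|x|<1,\ |y|<1,\ x\notin P\}$ embeds symplectically into
\begin{equation}\label{eq:W}
W=\{|x|<2,\ |y|<2,\ |x-p|>\rho_p\text{ for all }p\in P\}.
\end{equation}
\end{lemma}
\begin{proof}
Take a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$,
$-1/2\leq\chi'\leq0$ and $\spt\chi\subseteq[0,3)$. For $x\notin P$ put
\[
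b(x)=x+\sum_{p\in P}\rho_p\,\chi\left(\frac{|x-p|}{\rho_p}\right)
\frac{x-p}{|x-p|}.
\]
Then $b$ is a diffeomorphism from $\R^n\setminus P$ onto
$\{|x-p|>\rho_p\text{ for all }p\}$, and $|b(x)-x|\leq1$. The matrix $Db(x)$ is
symmetric, and its eigenvalues are at least $1/2$. So the cotangent lift
$(x,y)\mapsto(b(x),Db(x)^{-1}y)$ is the required embedding.
\end{proof}

\begin{lemma}\label{le:lift}
Let $\{\theta_s\}_{s\in\R}$ be a smooth family of symplectomorphisms of
$\R^{2n-2}$ with $\partial_s\theta_s=X_{H_s}\circ\theta_s$. Then
\[
\Phi(s,\sigma,w)=\big(s,\ \sigma-H_s(\theta_s(w)),\ \theta_s(w)\big)
\]
is a symplectomorphism of $\R^2\times\R^{2n-2}$.
\end{lemma}
\begin{proof}
Clearly $\Phi$ is a diffeomorphism. Put $K(s,w)=H_s(\theta_s(w))$. The map
$(s,w)\mapsto\theta_s(w)$ pulls $\omega_0$ back to $\omega_0+ds\wedge dK$. The
first two components of $\Phi$ contribute $ds\wedge d\sigma-ds\wedge dK$.
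\end{proof}

\begin{theorem}[Deformation theorem]\label{thm:def}
For any $R,r>0$ the following hold.
\begin{itemize}
\item There is a finite set $P\subseteq\R^n$ such that
$\{|x|<R,\ |y|<R,\ x\notin P\}$ embeds symplectically into $\cyl(r)$.
\item There is $c_0=c_0(n,R,r)>0$ such that every compact set
$K\subseteq\ball(R)$ of $\sigma$-finite $\HM^n$ measure with
$\HM^n(K^{rec})<c_0$ embeds into $\cyl(r)$.
\end{itemize}
\end{theorem}
\begin{proof}
For the first assertion we rescale so that $R=1$. Write $x=(s,\xi)$,
$y=(\sigma,\eta)$ and $w=(\xi,\eta)$, where $\xi,\eta\in\R^{n-1}$. Choose an
integer $m$ such that $\delta=4/(m+1)$ satisfies $\delta\leq1$ and
$16\delta\leq\pi r^2$, and put $s_j=-2+j\delta$ for $1\leq j\leq m$. We will cut
the domain at $s=s_j$, separate the pieces in the variable $w$, and wrap the
$(s,\sigma)$-plane around an annulus.

The critical set of $S(\xi)=c\sum_i\cos(\pi\xi_i)$ is $\Z^{n-1}$. Fix $c$ so
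large that $|\nabla S(\xi)|\geq1$ whenever $\dist(\xi,\Z^{n-1})\geq1/20$, and
let $c_1$ be a bound for $|S|$ and $|\nabla S|$. We define symplectomorphisms
$\Theta_0,\dots,\Theta_m$ of $\R^{2n-2}$ and bounded sets $A_0,\dots,A_m$ by
induction, starting from $\Theta_0=\id$. Suppose that $1\leq j\leq m$, and that
$\Theta_{j-1}$ and the sets $A_i$, $0\leq i\leq j-2$, are known. Choose, in this
order,
\begin{itemize}
\item $L_j>0$ with $\Theta_{j-1}^{-1}(A_i)\subseteq\{|\xi|<L_j,\ |\eta|<L_j\}$
for all $i\leq j-2$;
\item $h_j\in C_c^\infty(\R^{n-1})$ with $h_j(\eta)=(L_j+2)\eta_1$ for
$|\eta|\leq L_j$;
\item $T_j>2$ with $\spt h_j\subseteq\{|\eta|<T_j-2\}$;
\item $\delta_j\in(0,\delta]$ with $c_1T_j\delta_j\leq\delta$.
\end{itemize}
Put $S_j(\xi)=T_j\delta_jS(\xi/\delta_j)$, so that $|S_j|\leq\delta$ and
$|\nabla S_j|\leq c_1T_j$. The Hamiltonian flows of $S_j$ and $h_j$ are
\[
a_j^t(\xi,\eta)=(\xi,\eta-t\nabla S_j(\xi)),\qquad
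b_j^t(\xi,\eta)=(\xi+t\nabla h_j(\eta),\eta).
\]
Define
\[
\Theta_j=\Theta_{j-1}\circ b_j^1\circ a_j^1,\qquad
A_{j-1}=\Theta_{j-1}(\{|\xi|<2,\ |\eta|<2+c_1T_j\}).
\]
At the end put $A_m=\Theta_m(\{|\xi|<2,\ |\eta|<2\})$. We claim that
\begin{equation}\label{eq:disjoint}
A_i\cap A_j=\emptyset\quad\text{for }i\leq j-2.
\end{equation}
Since $a_j^1$ preserves $\xi$, we have
$A_j\subseteq\Theta_{j-1}\circ b_j^1(\{|\xi|<2\})$. On
$\Theta_{j-1}^{-1}(A_i)$ the map $(b_j^1)^{-1}$ lowers $\xi_1$ by $L_j+2$, so it
sends this set into $\{\xi_1<-2\}$. This proves \eqref{eq:disjoint}.

Let $P$ consist of the points $p=(s_j,\xi)$ with $1\leq j\leq m$,
$\xi\in\delta_j\Z^{n-1}$ and $|\xi|\leq3$, and put $\rho_p=\delta_j/10$ for such
a point. By Lemma \ref{le:holes} it is enough to embed the set $W$ in
\eqref{eq:W}. Put $I_j=[s_j-\delta_j/20,s_j+\delta_j/20]$. If a point of $W$ has
$s\in I_j$, then $\dist(\xi,\delta_j\Z^{n-1})\geq\delta_j/20$. Hence
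$|\nabla S_j(\xi)|\geq T_j$ at that point, and
\begin{equation}\label{eq:off}
\eta-\nabla S_j(\xi)\notin\spt h_j.
\end{equation}

Take smooth nondecreasing functions $t_j,\tau_j:\R\to[0,1]$ which rise from $0$
to $1$, with $\spt t_j'\subseteq(s_j-\delta_j/20,s_j)$ and
$\spt\tau_j'\subseteq(s_j,s_j+\delta_j/20)$. Put
\[
\theta_s=b_1^{\tau_1(s)}\circ a_1^{t_1(s)}\circ\cdots\circ
b_m^{\tau_m(s)}\circ a_m^{t_m(s)}.
\]
This family is generated by
$H_s=\sum_j(t_j'(s)S_j+\tau_j'(s)h_j)\circ\Theta_{j-1}^{-1}$. By \eqref{eq:off},
at every point of $W$ we have
\[
H_s(\theta_s(w))=\sum_j\big(t_j'(s)S_j(\xi)+\tau_j'(s)h_j(\eta-\nabla
S_j(\xi))\big)=\sum_jt_j'(s)S_j(\xi).
\]
Thus the map $\Phi$ of Lemma \ref{le:lift} sends $W$ into $\{|\sigma|<g(s)\}$,
where $g=2+\delta\sum_jt_j'$.

The right endpoints of $I_1,\dots,I_m$ divide $[-2,2]$ into consecutive closed
intervals $J_0,\dots,J_m$. Consider a point of $W$ with $s\in J_j$. If $j<m$,
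then \eqref{eq:off} gives
$\theta_s(w)=\Theta_j\circ a_{j+1}^{t_{j+1}(s)}(w)$. If $j=m$, then
$\theta_s(w)=\Theta_m(w)$. In both cases $\theta_s(w)\in A_j$. Note also that
$\int_{J_j}g\leq2(\delta+\delta/20)+\delta<4\delta$.

Let $G$ be a primitive of $g$. The map
\[
\Psi(s,\sigma,w)=\big(G(s)\bmod8\delta,\ \sigma/g(s),\ w\big)
\]
is a symplectic immersion of $\Phi(W)$ into
$(\R/8\delta\Z)\times(-1,1)\times\R^{2n-2}$. Suppose that two points of
$\Phi(W)$, with first coordinates $s$ and $s'$, have the same image. By
\eqref{eq:disjoint}, $s$ and $s'$ lie in equal or adjacent intervals $J_j$. Then
$|G(s)-G(s')|<8\delta$, so $s=s'$ and the points coincide. Hence $\Psi\circ\Phi$
embeds $W$. The annulus $(\R/8\delta\Z)\times(-1,1)$ is symplectomorphic to a
punctured disc of area $16\delta\leq\pi r^2$, and the first assertion follows.

For the second assertion, let $P$ be given by the first one for the radii $2R$
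and $r$, and put $\Pi(x,y)=x$. By Theorem \ref{thm:proj}, after a unitary
transformation we may assume that $\Pi(K^{irr})$ is null. The set of $v\in\R^n$
for which $\Pi(K)+v$ meets $P$ then has measure at most
$(\#P)\,\HM^n(K^{rec})$. Put $c_0=\HM^n(\{v\in\R^n:|v|<R\})/(1+\#P)$. Some $v$
with $|v|<R$ lies outside this set, and then $K+(v,0)$ is contained in the open
set $\{|x|<2R,\ |y|<2R,\ x\notin P\}$.
\end{proof}

\section{Negligible sets in $\R^{2n}$}
\begin{definition}
A set $X\subseteq\R^{2n}$ is called \emph{countably isotropic} if it is covered
by countably many smooth submanifolds on which $\omega_0$ vanishes.
\end{definition}

\begin{lemma}\label{le:position}
Let $X$ be countably isotropic, and let $E$ be a $\sigma$-compact negligible set.
Let $\mathcal{G}$ be the group of affine symplectic maps of $\R^{2n}$. Then
$g(X)\cap E=\emptyset$ for Haar almost every $g\in\mathcal{G}$.
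\end{lemma}
\begin{proof}
An isotropic submanifold is locally contained in a Lagrangian one. A Lagrangian
submanifold is locally the graph of a gradient in suitable unitary coordinates.
So it is enough to treat $X=\{(x,\nabla h(x)):x\in Q\}$, where
$Q\subseteq\R^n$ is compact and $h\in C^\infty(\R^n)$. The set
$\mathcal{B}=\{g\in\mathcal{G}:g(X)\cap E\neq\emptyset\}$ is then a countable
union of closed sets.

For a symmetric matrix $A$ and $b\in\R^n$, define $g_{A,b}\in\mathcal{G}$ by
$g_{A,b}(x,y)=(x,y+Ax+b)$, and put $\Pi_A(x,y)=y-Ax$. Fix $g\in\mathcal{G}$, and
let $E_g$ be the image of $g^{-1}(E)$ under the diffeomorphism
$(x,y)\mapsto(x,y-\nabla h(x))$. Then $E_g$ is negligible, and
\[
g\circ g_{A,b}\in\mathcal{B}\quad\Longrightarrow\quad b\in\Pi_A(E_g).
\]
Up to a linear isomorphism of the target, $\Pi_A$ is the orthogonal projection
onto the Lagrangian subspace $\{y=Ax\}^\perp$. These subspaces form a chart of
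the Lagrangian Grassmannian. By Theorem \ref{thm:proj}, $\Pi_A(E_g)$ is null for
almost every $A$. So for each $g$ we have $g\circ g_{A,b}\notin\mathcal{B}$ for
almost every $(A,b)$. By Fubini's theorem, $\mathcal{B}\,g_{A,b}^{-1}$ is null
for some $(A,b)$, and hence $\mathcal{B}$ is null.
\end{proof}

\begin{lemma}\label{le:exact}
Let $E\subseteq\ball(R)$ be relatively closed and negligible. Then every closed
$1$-form on $\ball(R)\setminus E$ is exact.
\end{lemma}
\begin{proof}
It suffices to show that a closed form $\theta$ has integral zero over any closed
polygon $\gamma\subseteq\ball(R)\setminus E$. The cone over $\gamma$ with vertex
$0$ is a compact subset of $\ball(R)$. Since $n\geq2$, it lies in finitely many
affine $n$-planes. By the first part of Theorem \ref{thm:proj}, for almost every
rotation the projections of $E$ along the rotated planes are null. Almost every
translation then makes the rotated planes disjoint from $E$. Choose such a rigid
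motion $g$ close to the identity. Then $g(\gamma)$ is homotopic to $\gamma$ in
$\ball(R)\setminus E$, and bounds a cone in $\ball(R)\setminus E$. Thus
$\int_\gamma\theta=0$.
\end{proof}

\section{Skeleta of hyperplane complements}\label{sec:skeleton}
Fix an integer $k\geq n(2n+1)$, and put
\[
\varepsilon_k=\frac{n(2n+1)}{k+1}<1.
\]
Choose linear forms $\ell_0,\dots,\ell_k$ on $\C^{n+1}$, any $n+1$ of which are
linearly independent, with $\ell_0$ the first coordinate. Let $D\subseteq\CP^n$ be
the union of the hyperplanes $\{\ell_j=0\}$, and put $M=\CP^n\setminus D$. We
identify $\{\ell_0\neq0\}$ with $\C^n$ by $w\mapsto[1:w]$, so that
$M\subseteq\C^n$.

We use $d^c=\frac{\sqrt{-1}}4(\bar\partial-\partial)$. Then
$d^c|w|^2=\lambda_0$, and $d^c\log|z|^2$ has integral $\pi$ over the unit circle
in $\C$. The Fubini--Study form is $\omega_{FS}=dd^c\log(1+|w|^2)$. Define on $M$
\[
h(w)=\frac1{k+1}\sum_{j=1}^k\log|\ell_j(1,w)|^2,\qquad\alpha=d^ch,\qquad
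f_0=\log(1+|w|^2)-h.
\]
The form $\alpha$ is closed. In homogeneous coordinates $z$, the function $f_0$
is the average of $\log(|z|^2/|\ell_j(z)|^2)$ over $0\leq j\leq k$. So it is
bounded below and tends to $+\infty$ at $D$.

\begin{lemma}\label{le:grad}
There is $c>0$ such that $|df_0|^2\geq ce^{f_0}$ outside a compact subset of $M$,
the norm being taken in the Fubini--Study metric.
\end{lemma}
\begin{proof}
A point of $D$ lies on $l\leq n$ of the hyperplanes. Near it there are
holomorphic coordinates $\zeta$ in which
$f_0+(k+1)^{-1}\sum_{j=1}^l\log|\zeta_j|^2$ is smooth. Put
$\mu=\min_{j\leq l}|\zeta_j|$. In a small neighborhood of the point we have
$|df_0|\geq c'/\mu$ and $e^{f_0}\leq c''\mu^{-2l/(k+1)}\leq c''\mu^{-2}$.
Finitely many such neighborhoods cover $D$.
\end{proof}

In particular the critical set of $f_0$ is compact. We choose
$h_1\in C_c^\infty(M)$ such that $f=f_0+h_1$ is a Morse function, and so small in
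$C^2$ that $\omega=\omega_{FS}+dd^ch_1$ is a K\"ahler form on $\CP^n$. Put
\[
\lambda_1=d^c\big(\log(1+|w|^2)+h_1\big),\qquad\lambda=d^cf=\lambda_1-\alpha.
\]
Thus $\lambda_1$ is a primitive of $\omega$ on $\C^n$, and $\lambda$ is a
primitive of $\omega$ on $M$.

Moser's argument, applied to the compactly supported deformation
$\omega_{FS}+t\,dd^ch_1$, shows that $(\C^n,\omega)$ is symplectomorphic to
$(\C^n,\omega_{FS})$. The map $z\mapsto z/\sqrt{1-|z|^2}$ identifies
$(\ball(1),\omega_0)$ with the latter. We fix a symplectomorphism
$\Upsilon:(\C^n,\omega)\to(\ball(1),\omega_0)$.

Let $\nabla$ be the gradient for the K\"ahler metric of $\omega$, and let
$\psi_t$ be the flow of $-\frac14\nabla f$. The sublevel sets of $f$ are compact,
so $\psi_t:M\to M$ is defined, and is an embedding, for all $t\geq0$. Since
$\omega(\frac14\nabla f,\cdot)=\lambda$, Cartan's formula gives
\begin{equation}\label{eq:liouville}
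\psi_t^*\lambda=e^{-t}\lambda.
\end{equation}

\begin{lemma}\label{le:skeleton}
There is a compact set $X\subseteq M$ such that
\begin{itemize}
\item for any open set $U\supseteq X$ and all large $t$, the set $\psi_t(M)$ is
contained in a compact subset of $U$;
\item $X_k=\Upsilon(X)\subseteq\ball(1)$ is countably isotropic.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{le:grad} there are $a,c>0$ such that
$\frac14|\nabla f|^2\geq ce^f$ on $\{f\geq a\}$. As long as a trajectory of
$\psi_t$ stays in this set, $e^{-f}$ increases along it at rate at least $c$.
Hence $\psi_{t_0}(M)\subseteq K=\{f\leq a\}$ for $t_0=e^{-a}/c$. The compact sets
$\psi_t(K)$ decrease with $t$, so $X=\bigcap_{t\geq0}\psi_t(K)$ has the first
property.

For $x\in X$, the trajectory $\psi_{-t}(x)$ exists for all $t\geq0$ and stays in
$K$. It therefore converges to one of the finitely many critical points of $f$.
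Thus $X$ is covered by the stable manifolds of $\nabla f$, which are smooth
injectively immersed submanifolds. If $v$ and $v'$ are tangent to one of them at
the same point, then by \eqref{eq:liouville}
\[
e^t\omega(v,v')=\omega(D\psi_{-t}v,D\psi_{-t}v')\to0\quad\text{as }t\to\infty.
\]
So $\omega(v,v')=0$.
\end{proof}

\section{Non-squeezing of skeleta}
We keep the notation of Section \ref{sec:skeleton}. The first lemma says that a
rational curve can place only a small fraction of its intersections with $D$ at
infinity. Its proof is the Wronskian argument familiar from Cartan's second main
theorem.

\begin{lemma}\label{le:wronski}
Let $v:\CP^1\to\CP^n$ be a nonconstant holomorphic map whose image is not
contained in $D$. Let $m_j(q)$ be the order of vanishing of $\ell_j\circ v$ at
$q$, and put $m(q)=\sum_{j=0}^km_j(q)$. Then
\[
\frac1{k+1}\sum_{q:\,m_0(q)=0}m(q)\geq1-\varepsilon_k.
\]
\end{lemma}
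\begin{proof}
Write $v$ in terms of homogeneous polynomials of degree $e\geq1$ without common
zero. They span a space of dimension $l+1\leq n+1$. Let
$a_0(q)<\dots<a_l(q)$ be the orders of vanishing at $q$ of the nonzero elements
of this space. The Wronskian of a basis vanishes at $q$ to order
$b(q)=\sum_i(a_i(q)-i)\geq a_l(q)-l$. Counting its zeros gives Pl\"ucker's
formula
\[
\sum_qb(q)=(l+1)(e-l)\leq(n+1)e.
\]
Each $\ell_j\circ v$ is a nonzero element of the space, and at most $n$ of them
vanish at any given $q$. Hence $m(q)\leq n\,a_l(q)\leq n(n+b(q))$. There are at
most $e$ points with $m_0(q)>0$, so
\[
\sum_{q:\,m_0(q)>0}m(q)\leq n^2e+n(n+1)e=(k+1)\varepsilon_ke.
\]
The lemma follows, since $\sum_qm(q)=(k+1)e$ and $e\geq1$.
\end{proof}

For $r,L>0$ put $O=\{x_1^2+y_1^2<r^2\}\times(-L,L)^{2n-2}$. We regard $O$
symplectically as an open subset of
\[
N=S^2\times\mathbb{T}^{2n-2},\qquad\mathbb{T}^{2n-2}=(\R/2L\Z)^{2n-2}.
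\]
Here $S^2$ has area $\pi r^2$, and the disc is identified with
$S^2\setminus\{\infty\}$.

\begin{lemma}\label{le:disc}
Let $J$ be an almost complex structure on $N$ which agrees with the product
complex structure near $\{\infty\}\times\mathbb{T}^{2n-2}$, and let $u:S^2\to N$
be $J$-holomorphic. If $\Delta\subseteq S^2$ is a smooth closed disc with
$u(\partial\Delta)\subseteq O$, then
\[
\int_\Delta u^*\omega_N\geq\int_{\partial\Delta}u^*\lambda_0.
\]
\end{lemma}
\begin{proof}
Since $O$ is convex, we can close up $u|_\Delta$ by a disc in $O$. We obtain a
map of a sphere into $N$, whose symplectic area is the difference of the two
integrals. As $\pi_2(\mathbb{T}^{2n-2})=0$, this area is $\pi r^2$ times the
degree of the first component. The first component of $u$ is holomorphic near
the preimage of $\infty$, and is not identically $\infty$. So this preimage is
finite and all its local degrees are positive. The added disc avoids
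$\{\infty\}\times\mathbb{T}^{2n-2}$, hence the degree is nonnegative.
\end{proof}

\begin{proposition}\label{prop:main}
Suppose $0<\kappa<1$, and put $\beta=\kappa\lambda_1+(1-\kappa)\alpha$. Let
$\iota:M\to\cyl(r)$ be an embedding with bounded image such that
$\iota^*\lambda_0-\beta$ is exact. Then
\[
r^2\geq(1-\kappa)(1-\varepsilon_k).
\]
\end{proposition}
\begin{proof}
Choose $L$ with $\iota(M)\subseteq O\subseteq N$. Note that
$\iota^*\omega_N=d\beta=\kappa\omega$.

\emph{Step 1. A limit curve.}
Fix $x_0\in M$, and put $G_i=\{f<f(x_0)+i\}$ for $i\geq1$. The image under
$\iota$ of the complex structure of $M$ is compatible with $\omega_N$. So there
is a compatible almost complex structure $J_i$ on $N$ which agrees with it near
the compact set $\iota(\overline{G_i})$, and agrees with the product structure
near $\{\infty\}\times\mathbb{T}^{2n-2}$. By Theorem \ref{thm:gromov} there is a
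$J_i$-holomorphic sphere $u_i:S^2\to N$ of area $\pi r^2$ through $\iota(x_0)$.
Put
\[
\Sigma_i=u_i^{-1}(\iota(G_i)),\qquad v_i=\iota^{-1}\circ u_i:\Sigma_i\to G_i.
\]
The map $v_i$ is holomorphic and proper, and
\begin{equation}\label{eq:area}
\int_{\Sigma_i}v_i^*\omega\leq\pi r^2/\kappa.
\end{equation}
No nonempty open subset of $\Sigma_i$ is compact, for otherwise $\Sigma_i=S^2$
and $u_i$ would be constant. Hence $v_i$ is nonconstant on every component. By
the proper mapping theorem, $C_i=v_i(\Sigma_i)$ is a closed analytic subset of
$G_i$ of pure dimension one. It contains $x_0$, and its area is bounded by
\eqref{eq:area}. By Theorem \ref{thm:bishop} we may assume that $C_i$ converges
in $M$, in local Hausdorff distance, to a set $C$ whose closure $\overline C$ is
a compact analytic curve.

\emph{Step 2. Branched coverings.}
Let $\nu:Y\to\CP^n$ be the normalization of an irreducible component of
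$\overline C$. Then $Y$ is a compact connected Riemann surface, and
$\nu(Y)\not\subseteq D$. One of the affine coordinates, say $w_1$, is nonconstant
on $\nu(Y)$. Let $F\subseteq Y$ be the finite set of points $y$ such that
$\nu(y)\in D$, or $\nu(y)$ is a singular point of $\overline C$, or
$d(w_1\circ\nu)(y)=0$. Choose holomorphic coordinates $z_y$ centered at the
points $y\in F$, defined on disjoint discs $\{|z_y|<4\}$, and put
\[
Y_s=Y\setminus\bigcup_{y\in F}\{|z_y|<s\},\qquad1\leq s\leq3.
\]
Consider the map
\[
\tau(y,\zeta)=\nu(y)+(0,\zeta)\in\C^n,\qquad y\in Y\setminus F,\
\zeta\in\C^{n-1}.
\]
It is injective on $\{\zeta=0\}$, and is a local biholomorphism at each point of
this set. Moreover $\nu(Y_1)$ is a compact set of regular points of $C$. So for
some $\eta>0$ the map $\tau$ embeds a neighborhood of
$Y_1\times\{|\zeta|\leq\eta\}$ into $M$, and
$\tau(Y_1\times\{|\zeta|\leq\eta\})$ meets $C$ only where $\zeta=0$. By the
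Hausdorff convergence there are $\eta_i\to0$ such that this compact set meets
$C_i$ only where $|\zeta|\leq\eta_i$.

For large $i$, the open set
$\Sigma_i'=v_i^{-1}(\tau(\intr Y_1\times\{|\zeta|<\eta\}))$ is nonempty. On it we
write $v_i=\tau(p_i,\zeta_i)$. Since $|\zeta_i|\leq\eta_i<\eta$ and $v_i$ is
proper, the holomorphic map $p_i:\Sigma_i'\to\intr Y_1$ is proper. No component
of $\Sigma_i'$ is compact, so $p_i$ is a finite branched covering on each
component.

Below, $c$ denotes constants which do not depend on $i$. By the coarea formula
and \eqref{eq:area},
\[
\int_2^3\operatorname{length}\big(v_i|_{p_i^{-1}(\partial Y_s)}\big)\,ds\leq c.
\]
For each large $i$ choose $s\in(2,3)$ such that the integrand is at most $c$ and
$\partial Y_s$ contains no critical value of $p_i$. Let $\Sigma$ be a component
of $p_i^{-1}(Y_s)$. It is a compact connected surface in $S^2$ with smooth
boundary. Hence the closure of $S^2\setminus\Sigma$ is a union of disjoint closed
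discs $\Delta_1,\dots,\Delta_l$, one for each boundary circle of $\Sigma$. We
orient these circles by $\gamma_a=\partial\Delta_a$.

The homotopy $\tau(p_i,t\zeta_i)$, $0\leq t\leq1$, joins $\nu\circ p_i$ to $v_i$.
Its restriction to $\partial\Sigma$ sweeps out an area of at most $c\eta_i$ in
$M$. Since $d\beta=\kappa\omega$, Stokes' theorem gives
\begin{equation}\label{eq:error}
\sum_{a=1}^l\left|\int_{\gamma_a}v_i^*\beta-\int_{\gamma_a}(\nu\circ
p_i)^*\beta\right|\leq c\eta_i.
\end{equation}

\emph{Step 3. A rational curve.}
Near $\gamma_a$, the map $p_i$ is an unbranched covering, of some degree $d_a$, of
a thin annulus around one of the circles $\{|z_y|=s\}$. So there is a holomorphic
coordinate $z$ near $\gamma_a$ in which $z_y\circ p_i=z^{d_a}$, and in which
$\Sigma$ is given by $|z|^{d_a}\geq s$. We attach to $\Sigma$ the disc
$\Delta_a'=\{|z|^{d_a}\leq s\}$, with center $q_a$, and extend $p_i$ to it by the
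same formula. Then $\partial\Delta_a'=\gamma_a$ as oriented circles.

Doing so for all $a$, we obtain a compact Riemann surface homeomorphic to
$\Sigma\cup\bigcup_a\Delta_a=S^2$. It is therefore $\CP^1$, and we have a
nonconstant holomorphic map $p:\CP^1\to Y$ extending $p_i|_\Sigma$. The map
$v=\nu\circ p$ satisfies the hypotheses of Lemma \ref{le:wronski}, and
$v^{-1}(D)\subseteq\{q_1,\dots,q_l\}$.

\emph{Step 4. The area of the discs.}
Let $\mathcal{A}$ be the set of indices $a$ with $m_0(q_a)=0$. For
$a\in\mathcal{A}$ we have $v(\Delta_a')\subseteq\C^n$, where $\lambda_1$ is
smooth. We apply Stokes' theorem to $\lambda_1$ and the argument principle to
$\alpha$, and get
\begin{equation}\label{eq:residue}
\int_{\gamma_a}v^*\beta=\kappa\int_{\Delta_a'}v^*\omega+(1-\kappa)\frac{\pi\,
m(q_a)}{k+1}\geq(1-\kappa)\frac{\pi\,m(q_a)}{k+1}.
\end{equation}
The discs $\Delta_a$ are disjoint, and $u_i^*\omega_N\geq0$. By Lemma
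\ref{le:disc} and the exactness of $\iota^*\lambda_0-\beta$,
\[
\pi r^2\geq\sum_{a\in\mathcal{A}}\int_{\Delta_a}u_i^*\omega_N\geq
\sum_{a\in\mathcal{A}}\int_{\gamma_a}u_i^*\lambda_0=
\sum_{a\in\mathcal{A}}\int_{\gamma_a}v_i^*\beta.
\]
Together with \eqref{eq:error}, \eqref{eq:residue} and Lemma \ref{le:wronski},
this yields
\[
\pi r^2\geq\pi(1-\kappa)(1-\varepsilon_k)-c\eta_i.
\]
We conclude by letting $i\to\infty$.
\end{proof}

\begin{theorem}\label{thm:skeleton}
Let $U\subseteq\ball(1)$ be an open neighborhood of $X_k$, and let
$\varphi:U\to\cyl(r)$ be a symplectic embedding. Suppose that
$(\Upsilon\circ\psi_t)^*(\varphi^*\lambda_0-\lambda_0)$ is exact on $M$ for all
large $t$. Then $r^2\geq1-\varepsilon_k$. In particular, this inequality holds
whenever $\varphi$ is exact.
\end{theorem}
\begin{proof}
By Lemma \ref{le:skeleton}, for large $t$ the map
$\iota=\varphi\circ\Upsilon\circ\psi_t$ is an embedding of all of $M$ with
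bounded image. Put $\kappa=e^{-t}$, and write $\equiv$ for equality modulo exact
forms. We have $\Upsilon^*\lambda_0\equiv\lambda_1$, since both are primitives of
$\omega$ on $\C^n$. We also have $\psi_t^*\alpha\equiv\alpha$, since $\alpha$ is
closed and $\psi_t$ is homotopic to the identity of $M$. By
\eqref{eq:liouville},
\[
\iota^*\lambda_0\equiv\psi_t^*\lambda_1=\psi_t^*(\lambda+\alpha)\equiv
\kappa\lambda+\alpha=\kappa\lambda_1+(1-\kappa)\alpha.
\]
Proposition \ref{prop:main} gives $r^2\geq(1-e^{-t})(1-\varepsilon_k)$, and we
let $t\to\infty$.
\end{proof}

\section{Barriers and small sets}
\begin{proof}[Proof of Theorem \ref{thm:barrier}]
By scaling we may assume that $R=1$. Choose $k$ with $1-\varepsilon_k>r^2$.
Suppose that $E\subseteq\ball(1)$ is relatively closed and negligible, and that
$\varphi:\ball(1)\setminus E\to\cyl(r)$ is a symplectic embedding. By Lemma
\ref{le:exact}, $\varphi$ is exact. The set $X_k$ is a compact countably
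isotropic subset of $\ball(1)$. By Lemma \ref{le:position} there is an affine
symplectic map $g$, close to the identity, with
$g(X_k)\subseteq\ball(1)\setminus E$. Then $\varphi\circ g$ is an exact embedding
of a neighborhood of $X_k$ into $\cyl(r)$. This contradicts Theorem
\ref{thm:skeleton}.

For the second assertion, take $P$ from Theorem \ref{thm:def}. Then
$\ball(R)\cap(P\times\R^n)$ is a barrier.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Again we assume that $R=1$, and choose $k$ with $1-\varepsilon_k>r^2$. The proper
Morse function $f$ has finitely many critical points, so $H_1(M;\R)$ is spanned
by finitely many smooth loops $\gamma_1,\dots,\gamma_l$. Let
$K_a\subseteq\ball(1)$ be the cone over $\Upsilon(\gamma_a)$ with vertex $0$, and
put
\[
X'=X_k\cup\bigcup_{a=1}^l\Big(K_a\cup\bigcup_{t\geq0}
\Upsilon(\psi_t(\gamma_a))\Big).
\]
By Lemma \ref{le:skeleton}, the loops $\Upsilon(\psi_t(\gamma_a))$ accumulate
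only on $X_k$ as $t\to\infty$. So $X'$ is a compact subset of $\ball(1)$.
Isotropic submanifolds have dimension at most $n$, and the added pieces are
smooth images of two-dimensional cylinders. Since $n\geq 2$, countably many
Lipschitz images of $\R^n$ cover $X'$.

Suppose that $\varphi$ embeds a neighborhood of $X'$ symplectically into
$\cyl(r)$. Each loop $\Upsilon(\psi_t(\gamma_a))$ bounds a piecewise smooth disc
in $X'$, so $\varphi^*\lambda_0-\lambda_0$ has integral zero over it. Thus
$(\Upsilon\circ\psi_t)^*(\varphi^*\lambda_0-\lambda_0)$ is exact on $M$ for large
$t$, which contradicts Theorem \ref{thm:skeleton}.

A compact negligible set $K$ lies in some ball and has $\HM^n(K^{rec})=0$. So the
second assertion follows from Theorem \ref{thm:def}.
\end{proof}

\begin{remark}
Theorem \ref{thm:barrier} gives no uniform lower bound for the $\HM^n$ measure of
a barrier, so it does not replace the explicit bound for Minkowski content in
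$\R^4$ proved in \cite{SSVZ}. It also concerns embeddings of
$\ball(R)\setminus E$ into cylinders only. We do not claim that the removal of a
negligible set preserves the Gromov width.
\end{remark}

\end{document}
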